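\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Master equations with local non-separable Hamiltonians]
{Global solutions of the master equation for mean field games with local, non-separable Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
We prove that the master equation of mean field games has a unique classical solution, for any time horizon and in any dimension, when the Hamiltonian is non-separable and depends pointwise on the density of players. A common noise is allowed. We assume the monotonicity condition of Lions, a growth condition that includes standard congestion models, and a monotone smoothing payoff. For local Hamiltonians, well-posedness was previously known only for short times and without common noise. For Hamiltonians of natural growth, the solution extends continuously to all probability measures. Finally, we show that the payoff cannot in general be taken local: in one dimension, with a smooth uniformly convex Hamiltonian and the monotone payoff $1-m$, the unique equilibrium may form a corner at the final time.
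\end{abstract}

\maketitle

\section{Introduction}

The mean field games system of Lasry and Lions \cite{LL} couples a backward equation for a value function with a forward equation for a density of players:
\begin{equation}\label{uEq}
u_t+\Delta u+\Hh(t,x,Du,m)=0,
\end{equation}
\begin{equation}\label{mEq}
m_t-\Delta m+\dv\big(m\Hh_p(t,x,Du,m)\big)=0.
\end{equation}
It is posed on $[t_0,T]\times\T^n$, where $\T^n=\R^n/\mathbb{Z}^n$, with
\begin{equation}\label{BC}
m(t_0)=m_0,\qquad u(T)=G(m(T)).
\end{equation}
Our signs are those of \cite{A1}, so that the players maximize. The Hamiltonian is \emph{local}, meaning that its last argument is the number $m(t,x)$. It need not be \emph{separable} into a function of $p$ plus a function of $m$. Models of congestion have both features.

When the players also share a Brownian noise of intensity $\beta\ge0$, the equilibria from all initial densities are described together by the master equation of Lions \cite{Lions}, \cite{CDLL}. Its unknown $U(t,x,m)$ is the value of the game to a player at $x$ when the density at time $t$ is $m$:
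\begin{multline}\label{master}
U_t+(1+\beta)\Delta U+\Hh(t,x,DU,m(x))
+\partial_mU\big[(1+\beta)\Delta m-\dv\big(m\Hh_p(t,\cdot,DU,m)\big)\big]\\
-2\beta\sum_{i}\partial_{x_i}\partial_mU[m_{x_i}]
+\beta\sum_{i}\partial_m^2U[m_{x_i},m_{x_i}]=0,\qquad U(T,\cdot,m)=G(m).
\end{multline}
Here $\partial_mU[\mu]$ is the derivative with respect to $m$ in the direction $\mu$. Integration by parts puts \eqref{master} in the form used in \cite{CDLL}.

Strong solutions of \eqref{uEq}--\eqref{BC} with a general local Hamiltonian were constructed by Ambrose \cite{A1}, for small data or for a small Hamiltonian. He related solvability to ellipticity, and suggested that convexity might play the role of smallness. Short-time results are in \cite{GV}, \cite{A2}, \cite{CGM}. For large data, Achdou and Porretta \cite{AP} constructed weak solutions of congestion models. Classical solutions in the separable case are the subject of \cite{GPS} and \cite{CG}. None of these works has a common noise.

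Global classical solutions of the master equation are known for nonlocal interactions, under Lasry--Lions monotonicity \cite{CDLL}, \cite{CCD}, and for non-separable Hamiltonians under displacement monotonicity \cite{GMMZ}. In these works the Hamiltonian is a smooth function on the space of measures, while a local Hamiltonian is not even defined at a singular measure. For this reason, Cardaliaguet's study of the many-player limit with local coupling \cite{C} uses the master equations of regularized games, whose bounds degenerate as the regularization is removed. The only well-posedness theorem we know for a local Hamiltonian is that of Ambrose and M\'esz\'aros \cite{AM}. It needs no monotonicity, but it holds for short times and for $\beta=0$.

We solve \eqref{master} for all $T>0$, $\beta\ge0$ and $n\ge1$, and for densities of any size. The Hamiltonian must satisfy Lions's monotonicity condition and one of three growth conditions. An example is the congestion Hamiltonian
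\[
\Hh=\frac{|p|^2}{2(1+m)^a}-F(t,x,m),\qquad 0\le a\le2,
\]
with $F$ bounded and nondecreasing in $m$. In this case $U$ also extends continuously to all probability measures. When $\Hh_p$ is bounded, the growth in $m$ is unrestricted. We do not treat quadratic Hamiltonians with unbounded couplings.

As in \cite{CDLL}, our payoff $G$ is smoothing, whereas \cite{A1} allows a local payoff. Our last theorem shows that this difference matters. With a local payoff and large data, convexity and monotonicity do not give solutions that are classical up to time $T$, even when $n=1$.

The proof continues the branch of weakly coupled solutions of \cite{A1} up to full coupling. The moving frame, continuation under monotonicity, and the use of conditional expectations come from \cite{PW} and \cite{CDLL}. For a local Hamiltonian, estimates in mean square do not suffice, because composition with $\Hh$ is not smooth in such norms. We therefore need two bounds that hold uniformly over the paths of the noise. One is for the linearized system. The other is a gradient bound for stochastic Hamilton--Jacobi equations of quadratic growth which uses no regularity of the coefficients.

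Section \ref{sec:ell} relates our hypotheses to ellipticity. Section \ref{sec:large} solves the system with common noise, and Section \ref{sec:master} solves the master equation. Section \ref{sec:corner} constructs the singular solution.

\section{A remark on monotonicity and ellipticity}\label{sec:ell}

Lions's condition is the nonnegativity of the quadratic form
\begin{equation}\label{Q}
\Qq(q,\mu)=m\,q\cdot\Hh_{pp}q+m\mu\,\Hh_{pm}\cdot q-\Hh_m\mu^2,\qquad (q,\mu)\in\R^n\times\R.
\end{equation}
The following computation is only motivation. Linearize \eqref{uEq}, \eqref{mEq}, freeze the coefficients, and look for multiples of $e^{i(\tau t+\xi\cdot x)}$. With $\tau'=\tau+\Hh_p\cdot\xi$, the real part of the determinant is, up to sign,
\[
|\xi|^4+\big((\tau')^2+m\tau'\,\Hh_{pm}\cdot\xi-m\Hh_m\,\xi\cdot\Hh_{pp}\xi\big).
\]
At high frequencies this behaves like $|\xi|^4+\tau^2$, whatever the Hamiltonian, so high norms should be controlled by low ones. The obstruction to solvability lies at moderate frequencies. When $\Hh_{pp}>0$, the expression in parentheses is nonnegative for all $(\tau',\xi)$ exactly when $\Qq\ge0$. It is thus Lions's condition that should replace smallness.

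A local payoff $u(T,x)=G(m(T,x))$ does affect high frequencies. Solving the two equations to leading order and substituting into the payoff condition produces the symbol
\[
1-\frac{m\,G'(m)\;\xi\cdot\Hh_{pp}\xi}{2|\xi|^2}.
\]
This is positive when $\Hh$ is convex and $G'\le0$. However, it depends on $Du$, so the problem becomes quasilinear at $t=T$. This is the source of the singularity in Section \ref{sec:corner}.

\section{The large data theorem}\label{sec:large}

\subsection{Duhamel formulation}

Fix $t_0\in[0,T]$. Let $W$ be the canonical $n$-dimensional Brownian motion on $[t_0,T]$, with $W(t_0)=0$ and augmented filtration $(\mathcal{F}_t)$. Write $\E_t$ for the conditional expectation given $\mathcal{F}_t$. The common noise displaces every player by $Z=\sqrt{2\beta}\,W$, and we work in the frame moving with $Z$. Set $\tr_zf=f(\cdot-z)$ and
\[
\Hh^z(p,m)=\Hh(t,x+z,p,m),\qquad G^z=\tr_{-z}\circ G\circ\tr_z.
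\]
We abbreviate $\Hh^{Z(t)}$ to $\Hh^Z$ and $G^{Z(T)}$ to $G^Z$. In the moving frame, $u$ and $m$ are adapted, \eqref{mEq} holds with $\Hh^Z$, and \eqref{uEq} holds with $\Hh^Z$ up to a martingale \cite{CDLL}. In terms of the operators
\[
I^+f(t)=\int_{t_0}^te^{(t-s)\Delta}f(s)\,ds,\qquad I^-f(t)=\int_t^Te^{(s-t)\Delta}f(s)\,ds
\]
of \cite{A1}, and with $p=Du$, the system is the case $\varepsilon=1$ of
\begin{align}
u(t)&=\varepsilon\,\E_t\Big[e^{(T-t)\Delta}G^Z(m(T))+I^-\big(\Hh^Z(p,m)\big)(t)\Big],\label{Du}\\
m(t)&=e^{(t-t_0)\Delta}m_0-\varepsilon\,I^+\dv\big(m\Hh_p^Z(p,m)\big)(t).\label{Dm}
\end{align}
Taking the gradient of \eqref{Du}, we obtain a closed equation for $Y=(p,m)$, which defines the map $\Nn$:
\begin{equation}\label{fix}
Y=\big(0,e^{(t-t_0)\Delta}m_0\big)+\varepsilon\Nn(Y).
\end{equation}

\subsection{Function spaces}

Let $|\cdot|_\sigma$ be the norm of $H^\sigma(\T^n)$ and $\langle\cdot,\cdot\rangle$ the inner product of $L^2$. Let $X^\sigma$ be the Banach space of adapted processes, scalar or vector valued, with continuous paths in $H^\sigma$ and
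\[
\|f\|_\sigma=\operatorname{ess\,sup}\ \sup_{t_0\le t\le T}|f(t)|_\sigma<\infty.
\]
If $f$ is bounded and continuous but not adapted, then $t\mapsto\E_tf(t)$ has a version in $X^\sigma$ with no larger norm. For finite sums of random variables times continuous functions of $t$, this follows from the continuity of Brownian martingales. The general case follows by approximation and Doob's inequality. We always use this version.

From now on $\sigma$ is an integer larger than $n/2+2$. Let $\Pp^\sigma$ be the set of positive probability densities in $H^\sigma$, an open subset of the hyperplane $\{\int m=1\}$. Set
\[
\Pp^\sigma_R=\{m\in\Pp^\sigma:\ |m|_\sigma\le R,\ m\ge1/R\},\qquad \Pp^\infty=\bigcap_\sigma\Pp^\sigma .
\]
Let $\mathcal{O}$ be the open set of $(p,m)\in X^\sigma$ for which $m$ is bounded below by a positive constant.

The space $H^\sigma$ is an algebra. Composition with a smooth function $\Theta(t,x,p,m)$, defined for $m>0$, is a $C^\infty$ map from $\mathcal{O}$ to $X^\sigma$. Each of its derivatives is bounded where $\|Y\|_\sigma$ and $1/m$ are bounded. We also have Moser's inequality \cite[Chapter 13]{Tay},
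\begin{equation}\label{moser}
\|\Theta^Z(Y)\|_\sigma\le C(1+\|Y\|_\sigma),
\end{equation}
in which $C$ depends on $Y$ only through pointwise bounds for $|p|$, $m$ and $1/m$.

\subsection{Operator estimates}

The operator $De^{s\Delta}$ has norm at most $Cs^{-1/2}$ on $H^\sigma$, and it maps $L^2$ to $H^\sigma$ uniformly for $s$ away from zero. Splitting the time integrals, we find for every $\delta>0$ that
\begin{equation}\label{smooth}
\|DI^+f\|_\sigma+\|\E_t DI^-f\|_\sigma\le\delta\|f\|_\sigma+C_\delta\|f\|_0.
\end{equation}

Next let $S$, $\Phi$, $\nu$ be adapted and bounded in $L^2$, let $\zeta$ be a random variable bounded in $H^1$, and suppose that
\[
w(t)=\E_t\big[e^{(T-t)\Delta}\zeta+I^-S(t)\big],\qquad \nu_t-\Delta\nu+\dv\Phi=0.
\]
Then
\begin{equation}\label{dual}
\langle w(t),\nu(t)\rangle=\E_t\Big[\langle\zeta,\nu(T)\rangle+\int_t^T\big(\langle S,\nu\rangle-\langle\Phi,Dw\rangle\big)\,ds\Big].
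\end{equation}
Indeed, the function $\hat w=e^{(T-t)\Delta}\zeta+I^-S$ solves $\hat w_t+\Delta\hat w=-S$, so the identity holds on each path with $\hat w$ in place of $w$. We then apply $\E_t$ and use that $\nu$ and $\Phi$ are adapted. The energy estimates for $\nu$ and $\hat w$ give
\begin{equation}\label{energy}
\frac{d}{dt}|\nu|_0^2\le|\Phi|_0^2,\qquad
|Dw(t)|_0^2\le\E_t\Big[|D\zeta|_0^2+\int_t^T|S|_0^2\,ds\Big].
\end{equation}

\begin{lemma}\label{lem:linear}
Let $S$ and $\Phi$ be pointwise linear functions of $(q,\mu)$, with progressively measurable coefficients bounded by $K$, such that
\[
\Phi\cdot q-S\mu\ge\theta|q|^2
\]
for some $\theta>0$. Let $\Gamma:L^2\to H^1$ be a random linear map of norm at most $K$, with $\langle\Gamma\nu,\nu\rangle\le0$ whenever $\int\nu=0$. Suppose that $\lambda\in[0,1]$ and that $q,\mu,f,g\in X^0$ satisfy
\[
q=f+\lambda Dw,\qquad \mu=g-\lambda I^+\dv\Phi,\qquad
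w(t)=\E_t\big[e^{(T-t)\Delta}\Gamma\mu(T)+I^-S(t)\big].
\]
Then $\|(q,\mu)\|_0\le C\|(f,g)\|_0$, where $C$ depends only on $n$, $T$, $K$, $\theta$.
\end{lemma}

\begin{proof}
Let $r=\|(f,g)\|_0$. The function $\nu=\mu-g$ has mean zero and vanishes at $t_0$. Set
\[
J(t)=\E_t\int_t^T|q|_0^2\,ds,\qquad \Xi(t)=|\nu(t)|_0^2+r^2+J(t).
\]
By \eqref{energy},
\begin{equation}\label{nuEnergy}
\frac{d}{dt}|\nu|_0^2\le C\big(|\nu|_0^2+|q|_0^2+r^2\big).
\end{equation}
Hence $\E_t\sup_{s\ge t}|\nu(s)|_0^2\le C\Xi(t)$, and the second part of \eqref{energy} gives $|Dw(t)|_0^2\le C\Xi(t)$.

Now apply \eqref{dual} with the flux $\lambda\Phi$. Since $\lambda Dw=q-f$ and $\nu=\mu-g$,
\[
\langle S,\nu\rangle-\langle\lambda\Phi,Dw\rangle\le-\theta|q|_0^2+Cr(|q|_0+|\mu|_0).
\]
Also $\langle\Gamma\mu(T),\nu(T)\rangle\le Cr|\nu(T)|_0$, and $|\langle w,\nu\rangle|\le C|Dw|_0|\nu|_0$ because $\nu$ has mean zero. Therefore
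\[
\theta J(t)\le C\big(|\nu(t)|_0+r\big)\,\Xi(t)^{1/2}.
\]
It follows that $\Xi(t)\le C(|\nu(t)|_0+r)^2$, and so
\[
|q(t)|_0\le C\big(|\nu(t)|_0+r\big).
\]
By continuity this holds almost surely for all $t$. Substituting it into \eqref{nuEnergy}, we obtain a closed forward inequality on each path. Gronwall's lemma gives $|\nu(t)|_0\le Cr$.
\end{proof}

\subsection{A gradient bound}

In the deterministic case the next lemma is classical, as is the exponential change of unknown in its proof \cite{LSU}. With noise we have no control of the martingale part of $u$. We therefore estimate only oscillations in $x$, after subtracting a martingale that is constant in $x$.

\begin{lemma}\label{lem:grad}
Let $u\in X^{\sigma+1}$ and $S\in X^\sigma$ satisfy $u(t)=\E_t[e^{(T-t)\Delta}u(T)+I^-S(t)]$. If
\[
|S|\le\Lambda(1+|Du|^2),\qquad |u(T)|+|\Delta u(T)|\le\Lambda,
\]
then $|Du|\le C(n,T,\Lambda)$.
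\end{lemma}

\begin{proof}
Extend the solution to $[T,T+1]$ by $u(t)=u(T)$, $S=-\Delta u(T)$ and $\mathcal{F}_t=\mathcal{F}_T$. For each $x$, the process $u(t,x)+\int_{t_0}^t(\Delta u+S)\,ds$ is a continuous martingale. Let $L$ be the essential supremum of $|Du|$. Let $\omega(r)$ be the essential supremum of $|u(t,x)-u(t,y)|$ over all $t$ and all $|x-y|\le r$. Duhamel's formula on $[t,t+h]$ and the subadditivity of $\omega$ give
\begin{equation}\label{Lbound}
L\le C_1h^{-1/2}\omega(h^{1/2})+C_1h^{1/2}\sup|S|,\qquad 0<h\le1,
\end{equation}
with $C_1=C_1(n)$.

Let $t<s$, and let $k$ be a bounded $\mathcal{F}_s$-measurable real random variable. For $t'\in[t,s]$ put
\[
\phi^\pm(t')=\exp\big(\pm\Lambda(u(t')-\E_{t'}k)\big).
\]
By It\^o's formula and convexity of the exponential, the drift of $\phi^\pm(\cdot,x)$ is at least
\[
\mp\Lambda\phi^\pm(\Delta u+S)=-\Delta\phi^\pm+\phi^\pm\big(\Lambda^2|Du|^2\mp\Lambda S\big)\ge-\Delta\phi^\pm-\Lambda^2\phi^\pm .
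\]
Thus $t'\mapsto\E_t\phi^\pm(t')$ is a subsolution of a backward heat equation, and
\begin{equation}\label{meanvalue}
\phi^\pm(t)\le e^{\Lambda^2(s-t)}\,\E_t\,e^{(s-t)\Delta}\phi^\pm(s).
\end{equation}
The choice $k=0$, $s=T$ shows that $|u|\le C$. In particular, the function $\Psi(r)=\exp(\Lambda\omega(r)/2)\ge1$ is bounded.

Let $K\ge1$, $r\le1/(2K)$, $t\le T$, $s=t+r^2$ and $|x-y|\le r/K$. Take for $k$ the midpoint of the range of $u(s)$ on the closed ball $B(x,Kr)$. Then $\phi^\pm(s)\le C$ everywhere, and on that ball
\[
\tfrac12\big(\phi^+(s)+\phi^-(s)\big)\le\cosh\big(\Lambda\omega(2Kr)/2\big)\le\tfrac12\big(\Psi(2Kr)+1\big).
\]
The heat kernel at time $r^2$ centered at $x$ has mass at most $C/K$ outside the ball. Its $L^1$ distance from the kernel centered at $y$ is at most $C/K$. By \eqref{meanvalue},
\[
e^{\Lambda(u(t,x)-u(t,y))/2}\le\tfrac12\big(\phi^+(t,x)+\phi^-(t,y)\big)
\le\tfrac12\big(\Psi(2Kr)+1\big)+C/K .
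\]
Hence
\[
\Psi(r/K)-1\le\tfrac12\big(\Psi(2Kr)-1\big)+C/K .
\]
Iteration gives $\Psi((2K^2)^{-j})-1\le C2^{-j}+C/K$. Since $K$ is arbitrary, $\omega(r)\to0$ as $r\to0$, at a rate depending only on $n$, $T$, $\Lambda$.

Finally, suppose that $L\ge1$, so that $\sup|S|\le2\Lambda L^2$. We may assume $C_1\Lambda\ge1$. Take $h^{1/2}=1/(4C_1\Lambda L)$ in \eqref{Lbound}. The last term is then at most $L/2$, and we find
\[
\omega\big(1/(4C_1\Lambda L)\big)\ge1/(8C_1^2\Lambda).
\]
This bounds $L$.
\end{proof}

\subsection{The first main theorem}

We take $\Hh\in C^\infty([0,T]\times\T^n\times\R^n\times(0,\infty))$ and make three assumptions.

\smallskip\noindent
{\bf (A1)} For every $\sigma$, $G$ is a $C^\infty$ map from $H^{-n-1}$ to $H^\sigma$, each of whose derivatives is bounded on bounded sets. If $m$ is a probability density and $\int\mu=0$, then $\langle G'(m)\mu,\mu\rangle\le0$.

\smallskip\noindent
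{\bf (A2)} On each compact set of values $(t,x,p,m)$, the form \eqref{Q} satisfies $\Qq(q,\mu)\ge\theta|q|^2$ for some $\theta>0$.

\smallskip\noindent
{\bf (A3)} For some constant $\Lambda$, one of the following holds:
\begin{enumerate}
\item[(i)] $|\Hh_p|\le\Lambda$;
\item[(ii)] $|\Hh|\le\Lambda(1+|p|^2)$ and $|\Hh_p|\le\Lambda(1+|p|)$;
\item[(iii)] $|\Hh(t,x,0,m)|\le\Lambda(1+m)^\alpha$ and $|\Hh_p|\le\Lambda(1+|p|)^{\gamma-1}$, where $1<\gamma<2$ and $0\le n\alpha(\gamma-1)<2-\gamma$.
\end{enumerate}

\begin{theorem}\label{thm:system}
Let $T>0$ and $\beta\ge0$, and assume {\bf(A1)}--{\bf(A3)}. For every $t_0\in[0,T]$ and $m_0\in\Pp^\sigma$, the system \eqref{Du}, \eqref{Dm} with $\varepsilon=1$ has exactly one solution with $(Du,m)\in\mathcal{O}$. The map $m_0\mapsto(u,m)$ is $C^\infty$ from $\Pp^\sigma$ to $X^{\sigma+1}\times X^\sigma$. This map, each of its derivatives, and $1/m$ are bounded on each $\Pp^\sigma_R$, uniformly in $t_0$.
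\end{theorem}

\begin{proof}
The map $\Nn:\mathcal{O}\to X^\sigma$ is $C^\infty$. In the first three steps, $Y=(p,m)\in\mathcal{O}$ is any solution of \eqref{fix} with $\varepsilon\in[0,1]$ and $m_0\in\Pp^\sigma_R$. The constants do not depend on $Y$, $\varepsilon$, $t_0$ or $m_0$. Since $m(T)$ is a probability density, $u(T)$ is bounded in every Sobolev space.

\emph{Step 1: pointwise bounds.} We claim that
\begin{equation}\label{apriori}
|p|\le C,\qquad 1/C\le m\le C.
\end{equation}
On each path, $m$ solves a linear Fokker--Planck equation with drift $\varepsilon\Hh_p^Z$. When the drift is bounded, the fundamental solution lies between two Gaussians, with constants depending only on $n$, $T$ and that bound \cite{Ar}. So the bounds for $m$ follow from a bound for $\Hh_p^Z(p,m)$.

In case (ii), Lemma \ref{lem:grad} bounds $p$, independently of $R$, and \eqref{apriori} follows. In case (i), we first obtain the bounds for $m$. Then $|\Hh^Z(p,m)|\le C(1+|p|)$, and Lemma \ref{lem:grad} applies.

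In case (iii), let $L=1+\sup|p|$ and $M=1+\sup m$. Write
\[
\varepsilon\Hh^Z(p,m)=\varepsilon\Hh^Z(0,m)+b\cdot p,
\]
with $b$ bounded and adapted. Apply \eqref{dual} to $u$ and to the solution $\nu$ of $\nu_t-\Delta\nu+\dv(b\nu)=0$ that starts at time $t$ from an arbitrary smooth probability density. This gives $|u|\le CM^\alpha$. Inequality \eqref{Lbound} did not use the growth of $S$, and it yields
\[
L\le Ch^{-1/2}M^\alpha+Ch^{1/2}(L^\gamma+M^\alpha).
\]
Duhamel's formula for $m$ on $[\max(t_0,t-h),t]$, together with $\int m=1$, yields
\[
M\le C+Ch^{-n/2}+Ch^{1/2}L^{\gamma-1}M.
\]
Take $h^{1/2}=cL^{1-\gamma}$ with $c$ small. We get $L^{2-\gamma}\le CM^\alpha$ and $M\le CL^{n(\gamma-1)}$. Because $n\alpha(\gamma-1)<2-\gamma$, this bounds $L$, and \eqref{apriori} follows.

\emph{Step 2: Sobolev bounds.} By \eqref{moser}, \eqref{smooth} and \eqref{apriori},
\[
\|Y\|_\sigma\le C+C\delta(1+\|Y\|_\sigma)+C_\delta .
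\]
For small $\delta$ this gives $\|Y\|_\sigma\le C$.

\emph{Step 3: the linearization.} We have $\Nn'(Y)(q,\mu)=(Dw,-I^+\dv\Phi)$, where $w$ is as in Lemma \ref{lem:linear} and
\[
S=\Hh_p^Z\cdot q+\Hh_m^Z\mu,\qquad
\Phi=m\Hh_{pp}^Zq+(\Hh_p^Z+m\Hh_{pm}^Z)\mu,\qquad \Gamma=(G^Z)'(m(T)).
\]
Here $\Phi\cdot q-S\mu=\Qq(q,\mu)$, so the lemma applies. For $\lambda\in[0,1]$ and $y\in X^\sigma$, it gives
\[
\|y\|_0\le C\|(I-\lambda\Nn'(Y))y\|_0 .
\]
By Step 2, the algebra property, \eqref{smooth} and {\bf(A1)}, we also have $\|\Nn'(Y)y\|_\sigma\le\frac12\|y\|_\sigma+C\|y\|_0$. Combining these,
\[
\|y\|_\sigma\le C\|(I-\lambda\Nn'(Y))y\|_\sigma .
\]
The method of continuity in $\lambda$ shows that $I-\varepsilon\Nn'(Y)$ is invertible on $X^\sigma$, with inverse of norm at most $C$.

\emph{Step 4: continuation.} Equation \eqref{fix} is explicit when $\varepsilon=0$. The implicit function theorem gives a $C^1$ branch of solutions, along which
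\[
\frac{dY}{d\varepsilon}=(I-\varepsilon\Nn'(Y))^{-1}\Nn(Y).
\]
The right side is bounded for $\varepsilon\le1$. A branch defined on $[0,\varepsilon_1)$ with $\varepsilon_1\le1$ therefore has a limit at $\varepsilon_1$. This limit lies in $\mathcal{O}$ by \eqref{apriori}, and the branch continues through it. So it reaches $\varepsilon=1$.

The difference of two solutions satisfies the equations of Lemma \ref{lem:linear} with $f=g=0$. The coefficients are the averages of those in Step 3 over the segment joining the two solutions, and averaging preserves the hypotheses of the lemma. This proves uniqueness.

Smoothness in $m_0$ follows from the implicit function theorem. Differentiating \eqref{fix} repeatedly and using Steps 2 and 3, we bound each derivative of $Y$. Finally, $u$ is given by \eqref{Du}.
\end{proof}

Assumption {\bf(A3)} entered only in Step 1. The theorem, and Theorem \ref{thm:master} below, hold under any other hypothesis that gives \eqref{apriori} for $0\le\varepsilon\le1$.

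\subsection{Examples}

Assumption {\bf(A1)} holds for any smooth payoff independent of $m$. It also holds for $G(m)=\rho*\phi(\cdot,\rho*m)$, where $\rho$ is smooth and even, and $\phi$ is smooth and nonincreasing in its second variable.

Suppose that $\Hh_{pp}>0$, that $\Hh_m\le0$, and that
\[
m(\Hh_{pm}\cdot q)^2\le-4\kappa\,\Hh_m\;q\cdot\Hh_{pp}q
\]
for a continuous function $\kappa(m)<1$. Then $\Qq\ge(1-\kappa)m\,q\cdot\Hh_{pp}q$, and {\bf(A2)} holds. In the next two examples $F(t,x,m)$ is smooth and nondecreasing in $m$.

The congestion Hamiltonians are
\[
\Hh=\frac{H(p)}{(1+m)^a}-F,
\]
where either $H=|p|^2/2$ and $\gamma=2$, or $H=(1+|p|^2)^{\gamma/2}$ with $1<\gamma<2$. Since $(H'\cdot q)^2\le\frac{\gamma}{\gamma-1}H\,q\cdot H''q$, we can take $\kappa=\frac{a\gamma}{4(\gamma-1)}\frac{m}{1+m}$. So {\bf(A2)} holds for $0\le a\le4(\gamma-1)/\gamma$, which is the full range of exponents in \cite{AP}. Case (ii) applies if $F$ is bounded, and case (iii) if $\gamma<2$ and $|F|\le C(1+m)^\alpha$ with $\alpha$ as there.

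Congestion with a speed limit leads to
\[
\Hh=\sqrt{|p|^2+m^{2a}}-m^a-F,\qquad 0\le a<2,
\]
for which $\kappa=a/2$. This falls under case (i), so that $F$ may be $\log m$, any positive power of $m$, or $e^m$.

\section{The master equation}\label{sec:master}

\subsection{The second main theorem}

We call $U$ a \emph{classical solution} of \eqref{master} if the following hold for every integer $\sigma>n/2+2$.
\begin{enumerate}
\item[(a)] For each $t$, the map $m\mapsto U(t,\cdot,m)$ is $C^\infty$ from $\Pp^\sigma$ to $H^{\sigma+1}$. This map and each of its derivatives are bounded on each $\Pp^\sigma_R$, uniformly in $t$.
\item[(b)] For $m\in\Pp^\infty$, the map $t\mapsto U(t,\cdot,m)$ is $C^1$ with values in $H^\sigma$, and \eqref{master} holds.
\end{enumerate}

\begin{theorem}\label{thm:master}
Let $T>0$ and $\beta\ge0$, and assume {\bf(A1)}--{\bf(A3)}. Then the master equation \eqref{master} has exactly one classical solution on $[0,T]$.
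\end{theorem}

\begin{proof}
We write $U(t,m)$ for $U(t,\cdot,m)$. To any $U$ satisfying (a) we associate
\[
V(t,z,m)=\tr_{-z}U(t,\tr_zm).
\]
Differentiating a translation costs one derivative in $x$. So $V(t,\cdot,\cdot)$ is $C^k$ from $\R^n\times\Pp^{\sigma+2k}$ to $H^\sigma$, with bounds uniform in $t$. Suppose that $U$ is also continuous in $t$ at each $m\in\Pp^\infty$. Then so are the derivatives of $V$ in $z$ and in smooth directions of $m$, because they are limits of difference quotients, uniformly in $t$. By the chain rule, the equation in \eqref{master} is the case $z=0$ of
\begin{equation}\label{Veq}
V_t+\Delta V+\beta\Delta_zV+\Hh^z(DV,m)+\partial_mV\big[\Delta m-\dv(m\Hh_p^z(DV,m))\big]=0.
\end{equation}
Translating, we see that the case $z=0$ implies \eqref{Veq} for all $z$.

\emph{Existence.} Define $U(t_0,m_0)=u(t_0)$, where $(u,m)$ is given by Theorem \ref{thm:system}. This is deterministic because $\mathcal{F}_{t_0}$ is trivial. It satisfies (a) and the terminal condition. We claim that
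\begin{equation}\label{flow}
u(t)=V(t,Z(t),m(t)),\qquad t_0\le t\le T.
\end{equation}
To see this, freeze the Brownian path up to time $t$, and let $z=Z(t)$. By Fubini's theorem, for almost every frozen path, $(\tr_zu,\tr_zm)$ solves \eqref{Du}, \eqref{Dm} on $[t,T]$ with noise $Z-z$ and initial density $\tr_zm(t)$. Uniqueness gives \eqref{flow}.

Let $m_0\in\Pp^\infty$, so that $(u,m)$ lies in every $X^\sigma$. By \eqref{Du} and \eqref{flow},
\[
U(t_0,m_0)=\E\,e^{h\Delta}V\big(t_0+h,Z(t_0+h),m(t_0+h)\big)
+\E\int_{t_0}^{t_0+h}e^{(s-t_0)\Delta}\Hh^Z(p,m)\,ds.
\]
The derivative $m_t$ is bounded and continuous in every $H^\sigma$. At $t_0$ it equals the deterministic function
\[
\dot m=\Delta m_0-\dv\big(m_0\Hh_p(t_0,\cdot,DU(t_0,m_0),m_0)\big).
\]
The variable $Z(t_0+h)$ is centered with covariance $2\beta hI$. Taylor's formula in $(z,m)$ therefore gives, in every $H^\sigma$,
\begin{multline*}
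\frac{U(t_0,m_0)-U(t_0+h,m_0)}{h}
=\big(\Delta V+\beta\Delta_zV+\partial_mV[\dot m]\big)(t_0+h,0,m_0)\\
+\Hh(t_0,\cdot,DU(t_0,m_0),m_0)+o(1).
\end{multline*}
The right side is bounded uniformly in $t_0$ and $h$, so $U(\cdot,m_0)$ is Lipschitz. By the first paragraph of the proof, the right side then converges as $h\to0$ to a continuous function of $t_0$. A continuous function with a continuous right derivative is $C^1$. This proves (b).

\emph{Uniqueness.} Let $\tilde U$ be another classical solution, with associated function $\tilde V$. Take $m_0\in\Pp^\infty$, and let $(u,m)$ be as above. Set
\[
\tilde u(t)=\tilde V(t,Z(t),m(t)),\qquad \tilde p=D\tilde u .
\]
The paths of $m$ are $C^1$ in every $H^\sigma$. We may thus apply It\^o's formula in $Z$ and the ordinary chain rule in $(t,m)$. Using \eqref{Veq} and $\tilde u(T)=u(T)$, we get $\tilde u(t)-u(t)=\E_tI^-S(t)$, where
\[
S=\Hh^Z(\tilde p,m)-\Hh^Z(p,m)+\partial_m\tilde V\Big[\dv\big(m\Hh_p^Z(p,m)-m\Hh_p^Z(\tilde p,m)\big)\Big].
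\]
By (a), $\partial_m\tilde V$ gains the derivative lost to the divergence, so $|S|_{\sigma+1}\le C|\tilde p-p|_{\sigma+1}$. The bounded function $e(t)=\E|\tilde p(t)-p(t)|_{\sigma+1}$ therefore satisfies
\[
e(t)\le C\int_t^T(s-t)^{-1/2}e(s)\,ds,
\]
and so vanishes. Hence $S=0$ and $\tilde U(t_0,m_0)=U(t_0,m_0)$. Since $\Pp^\infty$ is dense in $\Pp^\sigma$, we have $\tilde U=U$.
\end{proof}

\subsection{Singular measures}

Equation \eqref{master} has no meaning when $m$ is, for instance, an empirical measure. Nevertheless its solution can be evaluated there. Let $\Pp(\T^n)$ be the space of probability measures with the Wasserstein distance $d_1$. The next theorem covers the congestion Hamiltonians with bounded $F$.

\begin{theorem}\label{thm:measures}
Assume {\bf(A1)}, {\bf(A2)}, case {\rm(ii)} of {\bf(A3)}, and $m|\Hh_{pm}|\le\Lambda(1+|p|)$. Then $U$ extends to a continuous function on $[0,T]\times\T^n\times\Pp(\T^n)$ that is uniformly Lipschitz in $x$.
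\end{theorem}

\begin{proof}
By Lemma \ref{lem:grad}, $|DU|\le C$ independently of $m$. It therefore suffices to show that $U(t_0,\cdot)$ is uniformly continuous from $(\Pp^\infty,d_1)$ to $L^1$, uniformly in $t_0$.

Let $(p,m)$ and $(p',m')$ be the solutions starting from $m_0,m_0'\in\Pp^\infty$. Put $d=d_1(m_0,m_0')$, $q=p-p'$ and $\mu=m-m'$. Let $S$ and $\Phi$ be the differences of $\Hh^Z$ and of $m\Hh_p^Z$ along the two solutions. The drifts are bounded, so the Gaussian bounds of \cite{Ar} give $1/C_h\le m,m'\le C_h$ for $t\ge t_0+h$, whatever the initial densities.

As in Step 4 of the proof of Theorem \ref{thm:system}, $\Phi\cdot q-S\mu$ is an average of values of $\Qq$. It is thus nonnegative, and it is at least $|q|^2/C_h$ for $t\ge t_0+h$. By \eqref{dual} and {\bf(A1)},
\begin{equation}\label{qsmall}
\E\int_{t_0+h}^T|q|_0^2\,dt\le C_h\,\big|\langle U(t_0,m_0)-U(t_0,m_0'),m_0-m_0'\rangle\big|\le C_hd .
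\end{equation}

The hypothesis on $\Hh_{pm}$ lets us write
\[
\Phi=B\mu+\Phi_0,\qquad |B|\le C,\qquad \Phi_0=m\big(\Hh_p^Z(p,m)-\Hh_p^Z(p',m)\big).
\]
We have $\|\Phi_0\|_{L^1}\le C$ at all times, and $\|\Phi_0\|_{L^1}\le C_h|q|_0$ for $t\ge t_0+h$. Since $h$ is arbitrary, \eqref{qsmall} shows that $\E\int_{t_0}^T\|\Phi_0\|_{L^1}\,dt\to0$ as $d\to0$. By \eqref{Dm},
\[
\|\mu(t)\|_{L^1}\le\frac{Cd}{(t-t_0)^{1/2}}+C\int_{t_0}^t\frac{\|\mu(s)\|_{L^1}+\|\Phi_0(s)\|_{L^1}}{(t-s)^{1/2}}\,ds .
\]
Multiplying by $e^{-Kt}$ with $K$ large and integrating, we find that $\E\int_{t_0}^T\|\mu\|_{L^1}\,dt\to0$. Consequently
\[
\E|\mu(T)|_{-n-1}\le Cd+C\,\E\int_{t_0}^T\|\Phi\|_{L^1}\,dt\to0 .
\]
Finally, $\|S\|_{L^1}\le C$ at all times, and $\|S\|_{L^1}\le C_h(|q|_0+\|\mu\|_{L^1})$ for $t\ge t_0+h$. So \eqref{Du} gives
\[
\|U(t_0,m_0)-U(t_0,m_0')\|_{L^1}\le Ch+C_h\,o(1)\qquad\text{as }d\to0 .
\]
All of these estimates are uniform in $t_0$, $m_0$ and $m_0'$, and $h$ is arbitrary.
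\end{proof}

\section{Local payoffs, singular solutions}\label{sec:corner}

We now show that Theorem \ref{thm:system} fails for local monotone payoffs, already when $n=1$ and $\beta=0$. As in counterexamples to regularity for elliptic systems, such as \cite{SY}, we build the nonlinearity around a singular solution.

\begin{theorem}\label{thm:corner}
Let $n=1$ and $T>0$. There is a smooth Hamiltonian $\Hh(t,x,p)$, independent of $m$ and with $\frac12\le\Hh_{pp}\le C$, for which the following holds. The system \eqref{uEq}, \eqref{mEq} with
\[
m(0,x)=1,\qquad u(T,x)=1-m(T,x)
\]
has exactly one solution that is continuous on $[0,T]\times\T$ and classical for $t<T$. This solution is smooth except at the point $(T,0)$, and $m(T,x)=1-|x|$ near $x=0$.
\end{theorem}

Such a Hamiltonian satisfies {\bf(A2)} and case (ii) of {\bf(A3)}.

Put $s=T-t$ and $\eta=x/\sqrt s$. Let $\mathcal{S}_k$ be the space of smooth functions on $\{s\ge0\}\setminus\{(0,0)\}$ such that $f(\lambda^2s,\lambda x)=\lambda^kf(s,x)$ for $\lambda>0$. Parity will always refer to $x$.

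\begin{lemma}\label{lem:hom}
Let $k\ge2$ and $f\in\mathcal{S}_{k-2}$.
\begin{enumerate}
\item[(a)] If $f$ is even, there is an even $v\in\mathcal{S}_k$ with $v(0,\cdot)=0$ and $v_s-v_{xx}=f$.
\item[(b)] If $f$ is odd, there are an odd $\varphi\in C_c^\infty(\R\setminus\{0\})$ and an odd $v\in\mathcal{S}_k$ with $v(0,\cdot)=0$ and $v_s+v_{xx}=f+s^{k/2-1}\varphi(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x>0$, the equation $v_s\mp v_{xx}=f$ and the condition $v(0,\cdot)=0$ determine all derivatives of $v$ at $s=0$. By Borel's lemma we can realize them by a function $x^k\psi(s/x^2)$ with $\psi\in C_c^\infty([0,\infty))$, which we extend by parity. After subtracting this function, we may assume that $f=s^{k/2-1}\mathsf{f}(\eta)$ with $\mathsf{f}$ in the Schwartz class.

We seek $v=s^{k/2}\mathsf{v}(\eta)$ with $\mathsf{v}$ in the Schwartz class. The Fourier transform of the equation is
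\[
\xi\hat{\mathsf{v}}'+(k+1\pm2\xi^2)\hat{\mathsf{v}}=2\hat{\mathsf{f}},
\]
and it has the smooth solution
\[
\hat{\mathsf{v}}(\xi)=2\int_0^1\lambda^ke^{\mp\xi^2(1-\lambda^2)}\hat{\mathsf{f}}(\lambda\xi)\,d\lambda .
\]
With the upper sign this is a Schwartz function, which proves (a).

With the lower sign and $\mathsf{f}$ odd, suppose that $\int_0^\infty\xi^ke^{-\xi^2}\hat{\mathsf{f}}(\xi)\,d\xi=0$. For $\xi\neq0$ we may then replace $\int_0^1$ by $-\int_1^\infty$, and $\hat{\mathsf{v}}$ is again a Schwartz function. The condition on $\mathsf{f}$ says that it is orthogonal to the odd function $\int_0^\infty\xi^ke^{-\xi^2}\sin(\xi\eta)\,d\xi$, which is positive for small $\eta>0$. We can arrange this by adding a suitable $\varphi$ to $\mathsf{f}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corner}]
Write $m=M_x$. Equations \eqref{uEq} and \eqref{mEq} follow from
\begin{equation}\label{uM}
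u_s-u_{xx}=\Hh,\qquad M_s+M_{xx}=M_x\Hh_p .
\end{equation}
We first solve \eqref{uM} in formal series
\[
u=\sum_{k\ge1}u_k,\qquad M=x+\sum_{k\ge2}M_k,\qquad \Hh=\sum_{j\ge0}x^jH_j(p),
\]
where $u_k\in\mathcal{S}_k$ is even, $M_k\in\mathcal{S}_k$ is odd, and $H_j$ has the parity of $j$.

\emph{Step 1: the leading terms.} Let $u_1=e^{s\partial_x^2}|x|$ and $w=\partial_xu_1=\operatorname{erf}(\eta/2)$. The map $\eta\mapsto w$ is a diffeomorphism from $\R$ onto $(-1,1)$. We need $(\partial_s+\partial_x^2)M_2=H_0'(w)$.

Let $\chi$ be a smooth even function, nonincreasing for $\eta>0$, equal to $1$ on $[-3,3]$ and supported in $[-4,4]$. Put $\psi=e^{\eta^2/4}\chi$. Define the even function $\mathsf{n}$ by
\[
\mathsf{n}''=-\psi'/\eta,\qquad \mathsf{n}(0)=1,\qquad \mathsf{n}'(0)=0 .
\]
Then $\mathsf{n}-\eta\mathsf{n}'=\psi$. Hence $\mathsf{n}=-c|\eta|$ for $|\eta|\ge4$, where
\[
c=\int_0^\infty\frac{\psi'}{\eta}\,d\eta=\int_0^\infty\frac{\psi-1}{\eta^2}\,d\eta\ge\frac34-\frac13>0 .
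\]
The function $N=s\int_0^\eta\mathsf{n}$ belongs to $\mathcal{S}_2$, and $N(0,x)=-cx|x|/2$. Moreover $N_s+N_{xx}=\mathsf{a}(\eta)$, where $\mathsf{a}$ is odd and
\[
\mathsf{a}'=\tfrac12(\mathsf{n}-\eta\mathsf{n}')+\mathsf{n}''=-e^{\eta^2/4}\chi'/\eta\ge0 .
\]

Define the even function $H_0$ by $H_0(0)=0$ and $H_0'(w)=w+\frac{3}{2c}\mathsf{a}(\eta)$. The last term is constant near each of $w=\pm1$, and we extend it by those constants. Then $H_0$ is smooth and $1\le H_0''\le C$. Set
\[
M_2=\frac12\int_0^xu_1\,dx+\frac{3}{2c}N .
\]
This satisfies $(\partial_s+\partial_x^2)M_2=H_0'(w)$ and $M_2(0,x)=-x|x|/2$. Lemma \ref{lem:hom}(a) provides $u_2$ with $(\partial_s-\partial_x^2)u_2=H_0(w)$ and $u_2(0,\cdot)=0$.

\emph{Step 2: the higher terms.} For $j\ge1$, the terms of degree $j$ in \eqref{uM} are
\[
(\partial_s-\partial_x^2)u_{j+2}=x^jH_j(w)+f_j,\qquad
(\partial_s+\partial_x^2)M_{j+2}=x^jH_j'(w)+g_j .
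\]
Here $f_j\in\mathcal{S}_j$ is even, $g_j\in\mathcal{S}_j$ is odd, and both involve only terms already constructed. Lemma \ref{lem:hom}(b), applied to $g_j$, gives $M_{j+2}$ and $\varphi$. We define $H_j$ by $H_j(0)=0$ and $H_j'(w)=\eta^{-j}\varphi(\eta)$, with $H_j'=0$ outside $(-1,1)$. Part (a) then gives $u_{j+2}$. Both $u_{j+2}$ and $M_{j+2}$ vanish at $s=0$.

\emph{Step 3: summation.} We sum the series as in Borel's lemma, multiplying the terms after $u_1$, $M_2$ and $H_0$ by cutoffs on rapidly shrinking neighborhoods of the origin. We obtain a smooth periodic $H(x,p)$ with $|H_{pp}-H_0''|\le\frac12$. We also obtain $u$ and $M$, smooth away from the origin, with
\[
u(0,x)=|x|,\qquad M_x(0,x)=1-|x| .
\]
With $H$ in place of $\Hh$, the errors in \eqref{uM} vanish to infinite order at the origin, together with all of their derivatives.

Next multiply $u$ and $M-x$ by a smooth cutoff supported in a small parabolic neighborhood of the origin, and extend them periodically in $x$. Since $M-x$ vanishes to second order, $m=M_x$ is positive if the neighborhood is small. It has mean one, and $m=1$ at $s=T$. The function $1-m(0,x)-u(0,x)$ vanishes near $x=0$, so it is smooth, and we add it to $u$. Now $u=1-m$ at $s=0$. Define
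\[
B=\frac{M_s+M_{xx}}{M_x}-H_p(x,u_x),\qquad P=u_s-u_{xx}-H(x,u_x)-Bu_x .
\]
The derivatives of $u_x$ and $M_x$ grow at most like negative powers of the distance to the origin. So $B$ and $P$ vanish there to infinite order, and they are smooth on $[0,T]\times\T$. Equations \eqref{uM} hold exactly for
\[
\Hh(t,x,p)=H(x,p)+Bp+P .
\]

\emph{Step 4: uniqueness.} We return to the variable $t$. Let $(\tilde u,\tilde m)$ be another solution. Then $\tilde m\ge0$, and the two solutions have the same initial density. For $t<T$, the duality identity and $\Hh_{pp}\ge\frac12$ give
\[
\langle u-\tilde u,m-\tilde m\rangle(t)\ge\frac14\int_0^t\int_\T(m+\tilde m)\,|u_x-\tilde u_x|^2 .
\]
As $t\to T$, the left side tends to $-|m(T)-\tilde m(T)|_0^2$. Hence $\tilde u_x=u_x$. Then \eqref{mEq} gives $\tilde m=m$, and \eqref{uEq} with the payoff condition gives $\tilde u=u$.
\end{proof}

Adding $\frac12(p_2^2+\dots+p_n^2)$ to the Hamiltonian gives an example in every dimension.

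\end{document}
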